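\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\na}{\nabla}
\newcommand{\p}{\partial}
\newcommand{\e}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\G}{\Gamma}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ff}{\mathbf{f}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\NN}{\mathcal{N}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\supp}{supp}

\title[Euler flows in Delort's class with nonunique trajectories]{Weak solutions to the two-dimensional Euler equations in Delort's class with nonunique particle trajectories}
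\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Euler equations; vortex sheet; Lagrangian flow; renormalisation; convex integration}

\begin{document}

\begin{abstract}
We show that the Lagrangian description of an ideal planar fluid can break down at the regularity of vortex sheets. We construct weak solutions to the unforced Euler equations whose vorticity is an integrable function plus a nonnegative measure on a Jordan curve, and whose particle trajectories are nonunique for a non-negligible set of starting points. Bounded passive scalars advected by these solutions are neither unique nor renormalised. Such solutions exist for every compactly supported initial vorticity measure in $H^{-1}$, and there are examples with constant kinetic energy. The singular part of the vorticity may be arbitrarily small, but it cannot be absent. The proof has two ingredients: a sheet, wrinkled at all scales, which stirs the fluid that crosses it, and a convex integration scheme whose perturbations vanish near this sheet.
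\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Lagrangian problem for vortex sheets}
We consider the incompressible Euler equations in the plane:
\begin{equation}\label{Euler}
\p_tu+\dv(u\otimes u)+\na p=0,\qquad \dv u=0 .
\end{equation}
By a \emph{weak solution} we mean a distributional solution in $C_tL^2_{\rm loc}$. Following DiPerna--Majda~\cite{DM}, one speaks of vortex sheet regularity when $\omega=\curl u$ is a finite measure, with total variation bounded in time. \emph{Delort's class} consists of those vorticities whose singular part is nonnegative. Delort~\cite{Delort} proved global existence in this class; see Vecchi--Wu~\cite{VW} for the case where the absolutely continuous part is merely integrable.

Equation \eqref{Euler} is meant to describe the motion of fluid particles. One therefore wishes to know whether such a solution determines this motion. Does the equation
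\begin{equation}\label{ODE}
\dot X(t)=u(t,X(t))
\end{equation}
have a unique solution for almost every starting point? Are bounded solutions of
\begin{equation}\label{CE}
\p_t\rho+\dv(u\rho)=0
\end{equation}
determined by their initial data? Does $u$ have the \emph{renormalisation property}, that is, does $\beta(\rho)$ solve \eqref{CE} for every bounded solution $\rho$ and every $\beta\in C^1$? With the Euler equations in mind, De Lellis~\cite[\S6.2]{DL} asked the last question for all divergence-free fields in $L^\infty_tL^2_x$ whose vorticity is a measure. We show that the three answers are negative even for solutions of \eqref{Euler} in Delort's class.

\subsection{Flows of rough vector fields}
Uniqueness and renormalisation for \eqref{CE} hold for Sobolev fields by DiPerna--Lions~\cite{DPL}, and for $BV$ fields by Ambrosio~\cite{Amb}. Bouchut--Crippa~\cite{BC} constructed a unique regular Lagrangian flow when $\na u$ is a singular integral of an $L^1$ function. Crippa--Nobili--Seis--Spirito~\cite{CNSS} proved uniqueness and renormalisation for \eqref{CE} in $L^1\cap L^\infty$ in that setting. These results cover all Biot--Savart fields with $\omega\in L^\infty_tL^1_x$; see also \cite{BBC}.

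Nguyen~\cite{Ng} treated singular integrals of $BV$ functions. He also showed that uniqueness of the flow may fail if $\na u$ is a general singular integral of measures. Earlier counterexamples are due to Aizenman~\cite{Ai} and Depauw~\cite{Dep}. Crippa--Donadello--Spinolo~\cite{CDS} obtained nonuniqueness from a cascade that accumulates at an inflow boundary. None of these examples is an Euler flow with measure vorticity.

\subsection{Convex integration}
Convex integration was brought to \eqref{Euler} by De Lellis--Sz\'ekelyhidi~\cite{DLS}. Bru\`e--Colombo--Kumar~\cite{BCK} reached integrable vorticity by means of travelling Lamb--Chaplygin dipoles. Adapting their scheme, Li~\cite{Li} proved the following.

\smallskip\noindent
{\bf (L)} \emph{Let $\omega_0\in H^{-1}(\R^2)$ be a compactly supported signed measure and $\e>0$. There is a global weak solution $\bar u$ whose initial value is the Biot--Savart field of $\omega_0$. It is smooth after some time, and it differs from a fixed smooth field of size $O(|x|^{-1})$ by an element of $C([0,\infty[;L^2)$. Its vorticity lies in $C(]0,\infty[;L^1)$, with norm at most $|\omega_0|(\R^2)+\e$.}
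\smallskip

Li also showed that the \emph{vorticity} of these solutions is not renormalised if $\omega_0$ is unbounded. Bounded passive scalars, however, are unique and renormalised for them, by \cite{CNSS}. The same applies to the solutions in \cite{BCK}, and to the recent examples of nonuniqueness for \eqref{Euler} with $L^p$ vorticity \cite{Choi,Coi,HQSZ}. In all these works each individual velocity field has a well-defined flow.

\subsection{Main results}

\begin{theorem}\label{main}
Let $\bar u\in C([0,\infty[;L^2+L^3)$ be a weak solution of \eqref{Euler} which is smooth on some nonempty open set $\mathcal O\subset\,]0,\infty[\times\R^2$, and let $\e>0$. There are a weak solution $u$ of \eqref{Euler}, an interval $J=[t_0,t_1]$ and a disc $B$ with $J\times B\subset\mathcal O$, such that the following hold.
\begin{enumerate}
\item The difference $u-\bar u$ lies in $C_tL^2_x$ and vanishes outside a compact subinterval of $]0,\infty[$. Its curl is $\nu_t+f(t)$, where $f\in C_tL^1_x$ and $\nu_t$ is a nonnegative measure carried by a Jordan curve. Moreover,
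\[
\sup_t\Big(\|(u-\bar u)(t)\|_{L^2}+\|f(t)\|_{L^1}+\nu_t(\R^2)\Big)\le\e .
\]
\item Equation \eqref{CE} has a nonzero solution on $[0,t_1]\times\R^2$ with $|\rho|\le\1_B$ and $\rho=0$ for $t\le t_0$. The function $\rho^2$ does not solve \eqref{CE}.
\item The set of $x\in B$ for which \eqref{ODE} has more than one solution on $J$ with $X(t_0)=x$ is not Lebesgue null.
\end{enumerate}
\end{theorem}

One may take for $\bar u$ any classical solution with smooth, compactly supported vorticity. By \cite{CNSS}, the measure $\nu_t$ cannot then be dispensed with. Taking $\bar u$ from (L) gives the next statement, which is the only place where (L) is used.

\begin{corollary}\label{cor}
For every compactly supported signed measure $\omega_0\in H^{-1}(\R^2)$ and every $\e>0$, there is a global weak solution of \eqref{Euler} with initial vorticity $\omega_0$ for which {\rm(2)} and {\rm(3)} hold. Its vorticity lies in Delort's class for all $t>0$, and $\sup_t|\omega(t)|(\R^2)\le|\omega_0|(\R^2)+\e$.
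\end{corollary}

Conservation of energy does not restore the flow.

\begin{theorem}\label{energy}
There is a weak solution $u\in C(\R;L^2(\R^2))$ of \eqref{Euler} with $\|u(t)\|_{L^2}=1$ for all $t$, for which {\rm(2)} and {\rm(3)} hold. Its vorticity is the sum of an element of $C(\R;L^1)$ and a bounded family of nonnegative measures. Outside a compact time interval, $u$ is stationary and has integrable vorticity.
\end{theorem}

\subsection{Strategy of the proof}
We first build a field $b$ around a closed vortex sheet which advances \emph{through} the fluid. The strength of the sheet is required to be $K$ times the flux of fluid across it, where $K$ is a large constant. For a prescribed motion of the curve, this is a linear elliptic problem for the stream function. We then wrinkle the curve at the scales $N^{-k}$. The Stokes drift of the oscillating wrinkles stirs the fluid at depth $N^{-k}$. Since $K$ is large, the strength of the sheet stays positive, so its total variation does not grow with the number of scales. Each scale stretches material vectors by much more than $N$. Particles which cross the sheet arbitrarily close to each other therefore end up a definite distance apart.

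The field $b$ solves \eqref{Euler} up to an integrable Reynolds stress. We remove this stress with dipoles. Their irrotational tails would disturb the fine structure of the sheet, but they can be cut off in a thin layer around it at a small cost. As no particle returns to the sheet, the nonuniqueness survives each stage of the iteration.

The use of a cascade at an inflow boundary goes back to \cite{Dep,CDS}. The stirring is a localised version of Pierrehumbert's random sine flow~\cite{Pi}, and we analyse it by a drift argument in the manner of Hajek~\cite{Ha}. Potential flows were used to steer fluid particles by Glass--Horsin~\cite{GH}. The dipoles, the auxiliary force and the time corrector are those of \cite{BCK,Li}.

\subsection{Organisation}
In \S\ref{prelim} we collect notation and classical facts. In \S\ref{pert} we prove the perturbation lemma. The sheet is constructed in \S\ref{sheet}, and the theorems are proved in \S\ref{proof}. Some concluding remarks are given in \S\ref{remarks}.

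\section{Preliminaries}\label{prelim}

\subsection{Notation}
We identify $\R^2$ with $\mathbb C$ and write $x^\perp=ix$, $\na^\perp=(-\p_2,\p_1)$. Balls are denoted by $\B_r(x)$, and $\B_r=\B_r(0)$. The Leray projection is $\mathbf P=\na^\perp\Delta^{-1}\curl$. We write $F\equiv F'$ if $F-F'$ is a gradient. An \emph{Euler--Reynolds pair} $(u,R)$ consists of a divergence-free field and a symmetric tensor with $\p_tu+\dv(u\otimes u)\equiv\dv R$. The letters $C,c$ denote positive absolute constants.

On the boundary of a Jordan domain, $n$ is the outer normal, $\p_\tau$ is the derivative along $n^\perp$, and $[\,\cdot\,]$ is the outer trace minus the inner trace.

\subsection{The inverse of the divergence}
The symmetric tensor
\[
\RR F=\na\Delta^{-1}F+(\na\Delta^{-1}F)^\top-(\dv\Delta^{-1}F)\,{\rm Id}
\]
satisfies $\dv\RR F=F$. Let $F$ and $g$ be supported in a ball of radius $h$. If the moments of $F$ of order $0$ and $1$ vanish and $\int g=0$, then
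\begin{equation}\label{antidiv}
\|\RR F\|_{L^1}\le Ch\|F\|_{L^1},\qquad \|\RR\na^\perp g\|_{L^1}\le Ch\|g\|_{L^2}.
\end{equation}
Indeed, the kernel of $\RR$ is homogeneous of degree $-1$, and $\RR\na^\perp$ is bounded on $L^2$. This gives the bounds on the doubled ball. Outside it, Taylor expansion of the kernel gives decay of order $|x|^{-3}$.

\subsection{Lamb--Chaplygin dipoles}\label{dipole}
For each unit vector $\xi$ there is a Lipschitz, divergence-free field $\mathsf D=O(|x|^{-2})$ with $\dv(\mathsf D\otimes\mathsf D)\equiv\xi\cdot\na\mathsf D$. It has the form $\mathsf D=\mathbf P\mathsf W$, where $\mathsf W$ is even, Lipschitz, supported in $\overline\B_2$, and $\int\mathsf W=2\pi\xi$. See \cite[\S2]{BCK} or \cite[\S\S2.3, 3.1]{Li}. We set $\mathsf D_r=r^{-1}\mathsf D(\cdot/r)$ and $\mathsf W_r=r^{-1}\mathsf W(\cdot/r)$. Then $\|\mathsf D_r\|_{L^2}$ and $\|\curl\mathsf D_r\|_{L^1}$ do not depend on $r$, while $\|\mathsf D_r\|_{L^{3/2}}=Cr^{1/3}$ and $\|\mathsf W_r\|_{L^1}=Cr$.

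\subsection{Four classical facts}
\begin{itemize}
\item[(F1)] \emph{Jackson's theorem} \cite{Ch}. If $g\in C^l([0,1])$ and $L\ge2l$, some polynomial of degree at most $L$ is uniformly within $(C/L)^l\|g^{(l)}\|_\infty$ of $g$.
\item[(F2)] \emph{Beurling's estimate} \cite{GM}. Let $\G$ be a Jordan curve and $x\in\G$. Brownian motion started at $z$ first hits $\G$ outside $\B_\varrho(x)$ with probability at most $C(|z-x|/\varrho)^{1/2}$.
\item[(F3)] \emph{Quasidiscs are uniform} \cite{Ah,MS}. Suppose that any two points $x,y$ of a Jordan curve $\G$ bound an arc of diameter at most $10|x-y|$. Then, on either side of $\G$, they are joined by a unit-speed path $\gamma$ of length $L\le C|x-y|$ with $\dist(\gamma(s),\G)\ge c\min\{s,L-s\}$.
\item[(F4)] \emph{Superposition principle} \cite[\S3]{AC}. Let $u\in C(J;L^2_{\rm loc})$. If \eqref{ODE} has at most one solution for almost every starting point, then bounded, nonnegative, compactly supported solutions of \eqref{CE} are determined by their initial data.
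\end{itemize}

\section{The perturbation lemma}\label{pert}

The next lemma is a variant of the perturbation lemma in \cite{Li}. The new point is that the perturbations vanish on a \emph{fixed} neighbourhood of a prescribed thin set, and tend to zero in $L^{3/2}$.

\begin{lemma}\label{key}
Let $I$ be a compact interval, and let $\Sigma\subset\R\times\R^2$ be a compact set whose time slices are Lebesgue null. Let $R\in C(\R;L^1)$ be symmetric, vanish for $t\notin I$, and satisfy $\|R\|_{C_tL^1}\le\delta$. Let $\e>0$.

There are an open set $\NN\supset\Sigma$, divergence-free fields $w_j\in C_t(L^2\cap L^{3/2})\cap L^\infty_tW^{1,\infty}$ with $\curl w_j\in C_tL^1$, and symmetric tensors $R'_j\in C_tL^1$, all vanishing for $t\notin I$, such that $w_j=0$ on $\NN$,
\[
\p_tw_j+\dv(w_j\otimes w_j+R)\equiv\dv R_j',
\]
and, with an absolute constant $C_0$,
\[
\|R_j'\|_{C_tL^1}\le\e,\qquad \|w_j\|_{C_tL^2}+\|\curl w_j\|_{C_tL^1}\le C_0\sqrt\delta,\qquad \lim_{j\to\infty}\|w_j\|_{C_tL^{3/2}}=0 .
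\]
\end{lemma}

\begin{proof}
By compactness, the time slices of the $h$-neighbourhood of $\Sigma$ have area tending to zero as $h\to0$, uniformly in time.

\smallskip\noindent{\bf Step 1: Bars.}
Up to a multiple of the identity, $-R=\sum_{i=1}^4a_i\,\xi_i\otimes\xi_i$. Here the $\xi_i$ are the two axis directions and the two diagonal directions, and the $a_i$ are twice the positive and negative parts of the entries of the trace-free part of $-R$. We approximate each $a_i$ in $C_tL^1$ by a smooth $\tilde a_i\ge0$ with compact support in $(\mathring I\times\R^2)\setminus\Sigma$.

Fix $\eta\in C_c^\infty(]0,1[)$ with $\eta\ge0$ and $\int\eta=1$, and let $\bar\eta(s)=\int_0^s\eta$. The \emph{bar} with base point $x$, direction $\xi$ and length $L$ is the image of the probability measure $\eta^2\dd s/\|\eta\|_{L^2}^2$ under $s\mapsto x+L\bar\eta(s)\xi$. Let $\Omega_h$ be a radial mollifier supported in $\B_h$. Choose $L$ small and then $h\ll L$. Convolution with $\Omega_h$ and with the bar based at $0$ changes $\tilde a_i$ only slightly. Replacing this convolution by a Riemann sum, we get finitely many bars $\beta_\iota$, with base points $x_\iota$ and directions $\xi_\iota$, and smooth weights $\mathsf m_\iota(t)\ge0$, such that
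\[
\mathbf A:=\sum_\iota\mathsf m_\iota\,(\beta_\iota\star\Omega_h)\,\xi_\iota\otimes\xi_\iota,\qquad
\Big\|\mathbf A-\sum_ia_i\,\xi_i\otimes\xi_i\Big\|_{C_tL^1}\le\frac\e4,\qquad \sum_\iota\mathsf m_\iota\le C\delta=:\mathsf m .
\]
The sets $\supp\mathsf m_\iota\times\overline\B_{L+h}(x_\iota)$ are at positive distance from $\Sigma$.

\smallskip\noindent{\bf Step 2: Dipoles.}
Divide $I$ into cells of length $\mathsf T=|I|/j$. In each cell give the bar $\iota$ a time slot of length $\mathsf T_\iota=\mathsf m^{-1}\int_{\rm cell}\mathsf m_\iota$; these slots can be taken disjoint. Define $\mathsf a_0$ by $2\pi\mathsf a_0^2\|\eta\|_{L^2}^2=\mathsf m$. In a slot, with normalised time $s\in[0,1]$ and $\xi=\xi_\iota$, set
\[
\mathsf a=\mathsf a_0\eta(s),\qquad \mathsf c=x_\iota+L\bar\eta(s)\xi,\qquad r=\mathsf a_0\mathsf T_\iota/L,
\]
\[
V=\mathsf a\,\mathsf D_r(\cdot-\mathsf c),\qquad F=\dot{\mathsf a}\,\mathsf W_r(\cdot-\mathsf c),\qquad F_h=2\pi r\dot{\mathsf a}\,\Omega_h(\cdot-\mathsf c)\,\xi .
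\]
Outside the slots, set $V=F=F_h=0$. Since $\dot{\mathsf c}=\mathsf a\xi/r$, we have $\p_tV+\dv(V\otimes V)\equiv F$. The field $F-F_h$ has mean zero and is even about $\mathsf c$. Also $r|\dot{\mathsf a}|\le C\delta/L$, and $2r<h$ for large $j$. Hence, by \eqref{antidiv},
\[
\|\RR(F-F_h)\|_{C_tL^1}\le C\delta h/L\le\e/4,
\]
provided that $h/L$ was chosen small enough.

\smallskip\noindent{\bf Step 3: Time corrector.}
Integration by parts in time gives
\[
\int_{\rm slot}F_h\dd t=\dv\int_{\rm slot}2\pi\mathsf a^2\,\Omega_h(\cdot-\mathsf c)\,\xi\otimes\xi\dd t=\mathsf m\mathsf T_\iota\,\dv\big((\beta_\iota\star\Omega_h)\,\xi\otimes\xi\big).
\]
Thus $\mathfrak q(t)=\int_{-\infty}^t(\dv\mathbf A-F_h)$ vanishes at the ends of every cell. It has support in a fixed compact set, and it is $O(\mathsf T)$ together with all its spatial derivatives. The field $w'=V+\mathbf P\mathfrak q$ satisfies
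\[
\p_tw'+\dv(V\otimes V)\equiv F-F_h+\dv\mathbf A .
\]

\smallskip\noindent{\bf Step 4: Removing the tails near $\Sigma$.}
We have $w'=\na^\perp\Phi$, where $\Phi=\Delta^{-1}\curl\big(\mathsf a\mathsf W_r(\cdot-\mathsf c)+\mathfrak q\big)$. For large $j$, the field in brackets is supported at a fixed positive distance from a fixed bounded neighbourhood $\NN_0$ of $\Sigma$. Its $L^1$-norm is $O(\mathsf T)$. Its time derivative is
\[
F-\xi\cdot\na\big(\mathsf a^2r^{-1}\mathsf W_r(\cdot-\mathsf c)\big)+\p_t\mathfrak q,
\]
where $F$, $\mathsf a^2r^{-1}\mathsf W_r$ and $\p_t\mathfrak q$ are bounded in $L^1$ uniformly in $j$. So, on $\NN_0$, the function $\Phi$ and its spatial derivatives are $O(\mathsf T)$, while $\p_t\Phi$ is bounded \emph{uniformly in $j$}.

Fix $\Omega_*\in C_c^\infty(\R^2)$ with integral one, supported away from the spatial projection of $\NN_0$. Take $\chi\in C_c^\infty(\NN_0;[0,1])$ equal to one on a neighbourhood $\NN$ of $\Sigma$, and put
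\[
g=\chi\Phi-\Omega_*\int\chi\Phi\dd x,\qquad w_j=w'-\na^\perp g .
\]
Then $w_j=0$ on $\NN$. Moreover $\|\p_tg\|_{L^2}\le C_*|\supp\chi(t,\cdot)|^{1/2}+O(\mathsf T)$, with $C_*$ independent of $\chi$ and $j$. By \eqref{antidiv}, we can fix $\chi$ so that $\|\RR\na^\perp\p_tg\|_{C_tL^1}\le\e/4$ for all large $j$.

The required equation holds with
\[
R_j'=\Big(\mathbf A-\sum_ia_i\,\xi_i\otimes\xi_i\Big)+\RR(F-F_h)-\RR\na^\perp\p_tg+(w_j\otimes w_j-V\otimes V).
\]
As $j\to\infty$, $w_j-V$ tends to zero in $C_t(L^2\cap L^{3/2})$, and its curl tends to zero in $C_tL^1$. The estimates follow from \S\ref{dipole} and $\mathsf a\le C\sqrt\delta$, after discarding finitely many $j$.
\end{proof}

\section{Velocity field initialising the iteration scheme: a wrinkled sheet}\label{sheet}

This section is devoted to the following result.

\begin{proposition}\label{front}
There are a continuous family of Jordan domains $U_t\Subset\B_2$, $t\in[0,1]$, with Lebesgue null boundaries $\G_t$, and a function $\Psi$ with compact support in $]0,1[\times\B_3$, having the properties below. Here $b=\na^\perp\Psi$, $\mathcal U=\{(t,x):x\in U_t\}$ and $\Sigma=\{(t,x):x\in\G_t\}$.
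\begin{itemize}
\item[(a)] $\Psi$ is smooth off $\Sigma$, $\int\Psi\dd x=0$, and $\na\Psi,\p_t\Psi\in C_tL^2$.
\item[(b)] $\Delta\Psi$ is the sum of an element of $C_tL^1$ and a bounded family of nonnegative measures carried by $\G_t$.
\item[(c)] For each neighbourhood $\NN$ of $\Sigma$ there is a Lipschitz function $0\le\theta\le1$, with compact support in $\mathcal U$, such that $\theta=1$ on $\mathcal U\setminus\NN$ and $\p_t\theta+b\cdot\na\theta\ge0$.
\item[(d)] The equation $\p_t\rho+\dv(b\rho)=0$ has a nonzero solution with zero initial datum and $|\rho|\le\1_{\mathcal U}$.
\end{itemize}
\end{proposition}

All parameters are determined by one integer $\lambda$, which is a sufficiently large absolute constant:
\begin{equation}\label{param}
m=\lfloor\lambda^{3/2}\rfloor,\qquad M=\exp(\lambda^{5/4}),\qquad K=M^2,\qquad N=M^{20},\qquad \ell_k=N^{-k}.
\end{equation}
The two relations that matter are $\lambda\ll\log M$ and $\log N\ll m\ll\lambda^2$. The constants $C,c$ and those in $O(\cdot)$ do not depend on $\lambda$, whereas $C_\lambda,c_\lambda$ may.

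\subsection{Stirring by almost irrotational oscillations}
Fix $\beta\in C_c^\infty(]0,1[)$ with $\int\beta^2=1$, and $\vartheta\in C^\infty_c(\B_1;[0,1])$ equal to one on $\B_{1/2}$. Choose a smooth $0\le\chi\le1$, supported in $[-11,-1]$ and equal to one on $[-10,-2]$, with
\[
\|\chi\|_{C^3}\le C,\qquad \Big|\frac{\mathrm d^l}{\mathrm dw^l}\chi\big(\tfrac12\log w\big)\Big|\le(C\lambda)^l\quad\text{for }l\le\lambda .
\]
To obtain it, convolve a fixed cutoff in the variable $w$ with $\lambda$ box kernels of width $c/\lambda$. Put $a(z)=\vartheta(z/M)^2\chi(z_2)$.

A \emph{label} is a pair $(e,\varphi)\in\mathbb S^1\times[0,2\pi[$. It defines, for $0\le\sigma\le1/m$, the stream function
\begin{equation}\label{H}
H(\sigma,z)=m\lambda^{-2}\beta(m\sigma)^2\,a(z)\cos(\lambda e\cdot z+\varphi).
\end{equation}
The next lemma says that this flow becomes almost irrotational in the lower half-plane when it is composed with a small, rapid oscillation.

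\begin{lemma}\label{model}
For each label there is a smooth family of area-preserving diffeomorphisms $\Xi_\sigma$, with $\p_\sigma\Xi=(\na^\perp G)\circ\Xi$, such that $\Xi={\rm id}$ and $G=0$ for $|z|\ge M$ and for $\sigma$ near $0$ and $1/m$. For $l\le5$,
\begin{equation}\label{M1}
|\na^l(\Xi^{\pm1}-{\rm id})|\le M^{-1/3}e^{-|z_2|},\qquad |\na^lG|\le Me^{-|z_2|},\qquad |\na^l\p_\sigma G|\le M^2e^{-|z_2|}.
\end{equation}
For $l\le1$ and $z_2\le M^{-1/4}$,
\begin{equation}\label{M2}
|\na^l\Delta(G+H\circ\Xi^{-1})|\le\lambda^{-1}e^{-|z_2|}.
\end{equation}
\end{lemma}

\begin{proof}
{\bf Step 1.} Write $\lambda e=(\xi,\xi')$. Changing the signs of $e$ and $\varphi$ if necessary, assume $\xi\ge0$. In the variable $w=e^{2z_2}\in[0,1]$, let
\[
g(w)=-m\lambda^{-2}e^{i\varphi}\,\chi(\tfrac12\log w)\,w^{(i\xi'-\xi)/2-1}.
\]
Then $|g^{(l)}|\le e^{C\lambda}(C\lambda)^l$ for $l\le\lambda$. Apply (F1) to $g'''$ with $l=\lambda-3$, and integrate three times. This gives a polynomial $\sum_{j=1}^Lc_jw^{j-1}$, with $L\le C\lambda$, which is within $e^{-\lambda}$ of $g$ in $C^3([0,1])$. It is bounded by $e^{C\lambda}$ on $[0,1]$, so $|c_j|\le e^{C\lambda}$. Using best approximations makes the $c_j$ measurable in the label. Set
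\[
P(z)={\rm Re}\sum_{j=1}^Lc_j\,e^{(2j+\xi)z_2}e^{i\xi z_1}.
\]
For $z_2\le0$, the function $P+m\lambda^{-2}\chi\cos(\lambda e\cdot z+\varphi)$ and its derivatives up to order three are $O(\lambda^3e^{-\lambda}e^{2z_2})$. For $0\le z_2\le M^{-1/4}$ the same holds with an additional error $e^{C\lambda}M^{-1/4}$.

\smallskip\noindent{\bf Step 2.} For $1\le j\le L$, let $F_{\pm j}$ be the entire function which decays as $z_2\to-\infty$ and satisfies
\[
F_{\pm j}'(z)=(2j)^{-1/2}\big(c_je^{-ijz}\pm e^{-i(j+\xi)z}\big).
\]
The function $\Theta_1(\alpha,z)={\rm Re}\sum_{0<|j|\le L}e^{ij\alpha}F_j(z)$ is harmonic in $z$. Let $S=\na^\perp\Theta_1\cdot\na\p_\alpha\Theta_1$. As $\na\,{\rm Re}\,F=\overline{F'}$, the mean of $S$ in $\alpha$ is
\[
-\sum_{0<|j|\le L}j\,|F_j'|^2=-2P .
\]
Hence $\Theta_2=\int_0^\alpha(\frac12S+P)$ is periodic in $\alpha$.

\smallskip\noindent{\bf Step 3.} Let $\epsilon=M^{-1/2}$ and $\zeta(\sigma,z)=\beta(m\sigma)\vartheta(z/M)\vartheta_+(z_2)$, where the cutoff $\vartheta_+$ equals $1$ for $z_2\le1$ and $0$ for $z_2\ge2$. Define
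\[
\Theta(\sigma,z)=\epsilon\zeta\,\Theta_1(\sigma/\epsilon^2,z)+\epsilon^2\zeta^2\,\Theta_2(\sigma/\epsilon^2,z).
\]
For fixed $\sigma$, let $\Xi^s_\sigma$ be the flow of $\na^\perp\Theta(\sigma,\cdot)$ at time $s$, and put $\Xi_\sigma=\Xi^1_\sigma$. Variation of constants gives $G=\int_0^1(\p_\sigma\Theta)\circ\Xi_\sigma^{-s}\dd s$.

Write $O^*(\kappa)$ for a function whose $z$-derivatives of any fixed order are at most $e^{C\lambda}\kappa e^{-|z_2|}$. Then $\Theta=O^*(\epsilon)$, $\p_\sigma\Theta=O^*(\epsilon^{-1})$ and $\p^2_\sigma\Theta=O^*(\epsilon^{-3})$. This gives \eqref{M1}. In $\{z_2\le1\}$ we have $\na\zeta=O(1/M)$, and Taylor's formula in $s$ yields
\[
G=\p_\sigma\Theta-\tfrac12\na^\perp\Theta\cdot\na\p_\sigma\Theta+O^*(\epsilon)=\epsilon^{-1}\zeta\,\p_\alpha\Theta_1+\zeta^2P+O^*(\epsilon).
\]
The Laplacian of the first term on the right is $O^*(\epsilon^{-1}/M)=O^*(\epsilon)$. Also $H\circ\Xi^{-1}-H=O^*(\epsilon)$. Now \eqref{M2} follows from Step 1.
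\end{proof}

\subsection{A transmission problem}
Let $\G=\p U$ be a smooth Jordan curve and $\varpi$ a positive function on $\G$. We assume:
\begin{itemize}
\item[(G1)] within distance $10$ of each of its points, $\G$ is a graph with $C^3$-norm at most $1/100$;
\item[(G2)] any $x,y\in\G$ bound an arc of diameter at most $10|x-y|$;
\item[(G3)] $\varpi(x)\le2\varpi(y)(1+|x-y|)^{1/20}$ for all $x,y\in\G$.
\end{itemize}
For $z\notin\G$, let $d(z)=\dist(z,\G)$ and let $z'$ be a nearest point of $\G$. Let $\|\cdot\|_{l,z}$ be the $C^{l,1/2}$-norm on the part of $\B_1(z)$ lying on the same side of $\G$ as $z$. \emph{Piecewise smooth} means smooth up to $\G$ from either side. Put $\kappa=1$ in $U$ and $\kappa=K$ outside.

\begin{lemma}\label{elliptic}
Let $\ff$ be a compactly supported, piecewise smooth vector field with
\[
\|\ff\|_{1,z}\le K\varpi(z')e^{-d(z)}\quad(z\notin\G),\qquad \|\dv\ff\|_{0,z}\le\varpi(z')e^{-d(z)}\quad(z\in U).
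\]
Then the equation
\begin{equation}\label{hall}
\dv\big(\na\phi-K\1_U\na^\perp\phi+\ff\big)=0\quad\text{in }\R^2
\end{equation}
has a bounded, continuous, piecewise smooth solution, unique up to a constant. It satisfies
\begin{equation}\label{ell}
\|\na\phi\|_{1,z}\le C\kappa\,\varpi(z'),\qquad |\na^l\phi(z)|\le C\kappa\,\varpi(z')(1+d(z))^{\frac1{10}-l}\quad(l=1,2).
\end{equation}
Its oscillation on either side of $\G$ is at most $C\kappa({\rm diam}\,\G)^{1/10}\sup\varpi$.
\end{lemma}

\begin{proof}
For $x\in\G$ and $r\ge1$ define
\[
\Pi(x,r)=r^{1/20}\sup_{y\in\G}\varpi(y)\big(1+|x-y|/r\big)^{-1/20}.
\]
Then $\varpi(x)\le\Pi(x,1)\le2\varpi(x)$, and $s^{1/20}\le\Pi(x,sr)/\Pi(x,r)\le s^{1/10}$ for $s\ge1$. Moreover $\Pi(x,r)$ and $\Pi(y,r)$ are comparable if $|x-y|\le Cr$. On functions on $\G$, modulo constants, we use the norm
\[
\|g\|=\sup_x\frac{\|\p_\tau g\|_{C^{1,1/2}(\G\cap\B_1(x))}}{\varpi(x)}+\sup_{x,\,r\ge1}\frac{\osc_{\G\cap\B_r(x)}g}{\Pi(x,r)} .
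\]
Say that a function $h$ on one side of $\G$ has \emph{size $A$} if, with $r=1+d(z)$,
\[
\|\na h\|_{1,z}\le A\varpi(z'),\qquad |\na^lh(z)|\le A\,\Pi(z',r)r^{-l}\quad(l=1,2).
\]
Let $\mathsf B$ be Brownian motion and $T$ its hitting time of $\G$.

\smallskip\noindent{\bf Step 1: Harmonic extension.}
Let $Eg(z)=\E_zg(\mathsf B_T)$. For $x\in\G$, $r\ge1$ and $z\in\B_r(x)$, (F2) gives
\[
|Eg(z)-g(x)|\le C\|g\|\sum_{i\ge0}2^{-i/2}\Pi(x,2^ir)\le C\|g\|\,\Pi(x,r).
\]
By interior and boundary Schauder estimates, $Eg$ has size $C\|g\|$. The same sum shows that $E\varpi(z)\le C\Pi(x,r)$.

\smallskip\noindent{\bf Step 2: The source.}
Let $\phi_0$ be the bounded solution of $\Delta\phi_0=-\dv\ff$ off $\G$ with $\phi_0=0$ on $\G$. Start $\mathsf B$ at $z$ and let $r=1+d(z)$. With probability at least $cr^{-2}$, it stays in $\B_{Cr}(z)$, lies in $\B_1(z')$ at time $r^2$, and meets $\G$ in the next unit of time. By (G3),
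\[
\varpi(z')e^{-d(z)}\le C\,\E_z\big[\varpi(\mathsf B_T)(1+T)^{-2}\big].
\]
The Markov property then yields
\[
|\phi_0(z)|\le\E_z\int_0^T|\dv\ff|(\mathsf B_t)\dd t\le C\kappa\,\E_z\Big[\varpi(\mathsf B_T)\int_0^T\frac{\mathrm dt}{(1+T-t)^2}\Big]\le C\kappa\,E\varpi(z).
\]
Hence $\phi_0$ has size $C\kappa$, again by Schauder estimates.

\smallskip\noindent{\bf Step 3: The jump condition.}
Every solution has the form $\phi_0+Eg$. Since $\dv(\1_U\na^\perp\phi)=\p_\tau\phi\,\mathcal H^1|_\G$, equation \eqref{hall} becomes
\[
K\p_\tau g=[(\na\phi_0+\ff)\cdot n]+[\p_nEg].
\]
On each side, $\na\phi_0+\ff$ and $\na Eg$ are divergence-free and have zero total flux through $\G$. For the outer side this uses boundedness at infinity. The two jumps therefore have primitives $g_0$ and $\mathcal Tg$ on $\G$.

The flux through an arc from $x$ to $y$ equals the flux through the path in (F3). For $\na Eg$ it is at most
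\[
C\|g\|\int_0^{C|x-y|}\frac{\Pi(x,1+s)+\Pi(y,1+s)}{1+s}\dd s\le C\|g\|\,\Pi(x,1+|x-y|).
\]
Thus $\|\mathcal Tg\|\le C\|g\|$, and in the same way $\|g_0\|\le CK$. As $K$ is large, $g=K^{-1}(g_0+\mathcal Tg)$ has a unique solution, and $\|g\|\le C$. This gives all the estimates. Finally, $g\mapsto K\p_\tau g-[\p_nEg]$ is an elliptic pseudodifferential operator of order one on $\G$, so $g$ is smooth.
\end{proof}

The last operator is invertible modulo constants and depends smoothly on $\G$. So if $\G$ and $\ff$ depend smoothly on time, then $\phi$ does too.

\subsection{The hierarchy of sheets}\label{hier}
We construct, for $k\ge0$ and $t\ge0$, smooth families of Jordan domains $U^k_t$ with boundaries $\G^k_t$, and continuous, piecewise smooth functions $\psi^k$, such that
\begin{equation}\label{sheeteq}
\Delta\psi^k=K\nu^k,\qquad \nu^k:=\p_t\1_{U^k}+\dv(\1_{U^k}\na^\perp\psi^k)=\mu^k\,\mathcal H^1|_{\G^k},\qquad \mu^k>0 .
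\end{equation}
Thus $\G^k$ has normal speed $\na^\perp\psi^k\cdot n+\mu^k$, and $[\na\psi^k]=K\mu^kn$. We start from
\[
r(t)=\sqrt{1+2t},\qquad U^0_t=\B_{r(t)},\qquad \psi^0=K\log\max\{|x|,r(t)\},\qquad \mu^0=1/r(t).
\]
We maintain the following hypothesis, which is clear for $k=0$.

\smallskip\noindent
$({\rm I}_k)$ \emph{Let $x\in\G^k_t$, and take $\ell_k$ and $\mu^k(t,x)$ as the units of length and velocity. In $\B_{10}(x)$ we have $\|\mu^k-1\|_{C^{1,1/2}}\le\frac1{10}$, and $\|\na^2\psi^k\|_{C^{0,1/2}}\le K^2$ on either side. If $k\ge1$, then {\rm(G1)} holds.}
\smallskip

Let $k\ge1$ and suppose that the previous levels have been constructed. All the domains will have area $\pi(1+2t)$, so $\nu^{k-1}_t$ has mass $2\pi$. We parametrise $\G^{k-1}_t$ by this mass, starting from the point $\Phi^{k-1}_t(1)$, where $\Phi^0_t(x)=r(t)x$ and $\Phi^k$ is defined below.

\subsubsection{Carriers}
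Take a Poisson process on $[0,\infty[\times[0,2\pi[$ with intensity $1/(M\ell_k^2)$, independent of the previous levels. Each of its points marks a time and a point of $\G^{k-1}$, which we call a \emph{candidate}. A candidate becomes a \emph{carrier} if no living carrier of level $k$ is within distance $4M\ell_k$ of it. A carrier has a position $\mathsf c\in\G^{k-1}_t$ and a clock $\sigma$, which starts at $0$. They obey
\[
\dot{\mathsf c}=(\na^\perp\psi^{k-1}+\mu^{k-1}n)(t,\mathsf c),\qquad \dot\sigma=\mu_{\mathsf c}/\ell_k,\qquad \mu_{\mathsf c}:=\mu^{k-1}(t,\mathsf c),
\]
where we use the inner trace of $\na^\perp\psi^{k-1}$. The carrier dies when $\sigma=1$. Its life consists of $m$ \emph{steps} of clock length $1/m$, and each step receives an independent, uniformly distributed label. During a step we use the $H,G,\Xi$ of its label.

Let $Q$ be the rotation taking $\mathbf e_2$ to the normal at the carrier's birth. Its local coordinate is $z=Q^\top(x-\mathsf c)/\ell_k$, and its \emph{patch} is $\{|z|<M\}$.

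By $({\rm I}_{k-1})$, the tangential derivative of the field that moves the carriers is at most $CK^2\mu^{k-1}/\ell_{k-1}$. During one life, the normal at $\mathsf c$ therefore turns by $O(K^2/N)$, and the distance between nearby carriers changes by a factor $1+O(K^2/N)$. So living carriers stay at least $3M\ell_k$ apart. Also, for $|z|\le10M$, the curve $\G^{k-1}$ is within $O(1/M)$ of $\{z_2=0\}$ in $C^3$, with $U^{k-1}$ below it.

\subsubsection{The new sheet}
In each patch let $p$ be the linear function with $\na^\perp p=\dot{\mathsf c}$, and set
\[
\Xi^k(x)=\mathsf c+\ell_kQ\,\Xi(z),\qquad \mathsf H=\ell_k\mu_{\mathsf c}H(z),\qquad \mathsf G=p-p\circ(\Xi^k)^{-1}+\ell_k\mu_{\mathsf c}G(z).
\]
Outside the patches set $\Xi^k={\rm id}$ and $\mathsf H=\mathsf G=0$. Then $\p_t\Xi^k=(\na^\perp\mathsf G)\circ\Xi^k$. Define
\begin{equation}\label{tilde}
\Phi^k=\Xi^k\circ\Phi^{k-1},\qquad U^k=\Xi^k(U^{k-1}),\qquad \tilde\psi^k=(\psi^{k-1}+\mathsf H)\circ(\Xi^k)^{-1}+\mathsf G .
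\end{equation}
The map $\Xi^k$ carries the trajectories of $\na^\perp(\psi^{k-1}+\mathsf H)$ to those of $\na^\perp\tilde\psi^k$. As $\mathsf H$ vanishes near $\G^{k-1}$, it follows that
\[
\p_t\1_{U^k}+\dv(\1_{U^k}\na^\perp\tilde\psi^k)=\Xi^k_\#\nu^{k-1}.
\]
In a patch let $\hat\psi=(\psi^{k-1}-p)\circ(\Xi^k)^{-1}$ and $\mathbf S=(D\Xi^k(D\Xi^k)^\top)\circ(\Xi^k)^{-1}$. A change of variables gives $K\Xi^k_\#\nu^{k-1}=\dv(\mathbf S\na\hat\psi)$. Hence $\Delta\tilde\psi^k-K\Xi^k_\#\nu^{k-1}=\dv\ff$, where $\ff=0$ outside the patches and
\begin{equation}\label{f}
\ff=({\rm Id}-\mathbf S)\na\hat\psi+\mu_{\mathsf c}\,Q\,\na(G+H\circ\Xi^{-1})(z)
\end{equation}
inside them. Let $\phi^k$ solve \eqref{hall} for $U^k_t$ and this $\ff$, with $\phi^k(t,0)=0$. Put
\[
\psi^k=\tilde\psi^k+\phi^k .
\]
Then the identities in \eqref{sheeteq} hold, with $\nu^k=\Xi^k_\#\nu^{k-1}+\p_\tau\phi^k\,\mathcal H^1|_{\G^k}$.

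\begin{lemma}\label{induction}
With $\ell_k$ as the unit of length, Lemma~\ref{elliptic} applies to $\G^k_t$ and $\ff$, with $\varpi=C\lambda^{-1}\mu^{k-1}\circ(\Xi^k)^{-1}$. Moreover $({\rm I}_k)$ holds, and
\begin{equation}\label{ratio}
\tfrac12\le\mu^k\circ\Xi^k/\mu^{k-1}\le2 .
\end{equation}
\end{lemma}

\begin{proof}
Condition (G1) follows from \eqref{M1}, since $\G^{k-1}$ is flat at the scale $\ell_k$ up to $O(1/N)$.

Let $x,y\in\G^k$. If $|x-y|\le\ell_k$, then (G2) and (G3) are clear. Otherwise let $j\ge0$ be the least index with $|x-y|>\ell_{j+1}$. The map $\Xi^k\circ\dots\circ\Xi^{j+1}$ moves points by at most $2M^{-1/3}\ell_{j+1}$. So the preimages of $x,y$ on $\G^j$ are within $2\ell_j$ of each other, unless $j=0$. They bound an arc whose diameter is at most twice their distance, and (G2) follows. The values of $\mu^j$ at these preimages have ratio at most $2$. By \eqref{ratio} at the earlier levels,
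\[
\varpi(x)/\varpi(y)\le2\cdot4^{k-1-j}\le2(|x-y|/\ell_k)^{1/20},
\]
which is (G3).

In a patch, $({\rm I}_{k-1})$ and the equation for $\mathsf c$ show that $\na(\psi^{k-1}-p)$ has $C^{1,1/2}$-norm at most $C\kappa\mu_{\mathsf c}$. By \eqref{M1}, the first term of \eqref{f} has norm at most $C\kappa M^{-1/3}\mu_{\mathsf c}e^{-d}$. The second term has norm at most $CM\mu_{\mathsf c}e^{-d}$, and $M\le K/\lambda$. By \eqref{M2}, its divergence in $U^k$ has norm at most $C\lambda^{-1}\mu_{\mathsf c}e^{-d}$. Thus Lemma~\ref{elliptic} applies.

By \eqref{ell} on the inner side, $\p_\tau\phi^k$ has $C^{1,1/2}$-norm $O(\lambda^{-1}\mu^{k-1})$. The density of $\Xi^k_\#\nu^{k-1}$ is, in each ball of radius $10$, a constant close to $\mu^{k-1}$ up to a relative error $O(M^{-1/3})$ in $C^{1,1/2}$. This proves \eqref{ratio} and the first bound in $({\rm I}_k)$. The Hessians of $\tilde\psi^k$ and $\phi^k$ have norm at most $CK\le K^2$.
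\end{proof}

All these estimates hold for every realisation. The construction is also \emph{causal}: the objects at time $t$ depend only on the candidates up to time $t$ and on the labels of the steps begun before $t$.

\subsection{Regularity in time, and the limit field}
In this subsection $0\le t\le1$. We call a quantity attached to level $k$ \emph{tame} if it is bounded by $C_\lambda C^k$. Since $N$ is large, a tame quantity times $\ell_k^{1/100}$ is summable in $k$. Note that $2^{-k-1}\le\mu^k\le2^k$, and that $\Phi^k_t$ is bi-Lipschitz with constant $2^{k+1}$.

\begin{lemma}\label{time}
Let $g_k=\psi^k-\psi^{k-1}$. Then $|\na g_k|$, $\ell_k^{-9/10}|g_k|$ and $\ell_k^{1/10}|\p_tg_k|$ are tame.
\end{lemma}

\begin{proof}
H\"older norms are taken with $\ell_k$ as the unit of length. By \eqref{tilde} and \eqref{ell},
\[
\sup|\na\psi^k|\le C\sup|\na\psi^{k-1}|+CK2^k .
\]
So $\na\psi^k$ and $\dot{\mathsf c}$ are tame, and so is $(\tilde\psi^k-\psi^{k-1})/\ell_k$. The oscillation bound for $\phi^k$ now gives the first two claims.

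Let $v^k=\p_t\Phi^k\circ(\Phi^k)^{-1}$ and $D_k=\p_t+v^k\cdot\na$. The field $v^k$ is the push-forward of $v^{k-1}$ by $\Xi^k$, plus $\na^\perp\mathsf G$. Its $C^3$-norm on $\B_3$ is therefore tame. Also $D_k(h\circ(\Xi^k)^{-1})=(D_{k-1}h)\circ(\Xi^k)^{-1}$ for any $h$. Put
\[
\Lambda_k=\sup_{t\le1}\ \sup_{d(z)\le1}\|\na D_k\psi^k\|_{1,z},\qquad \Lambda_k'=CM\Lambda_{k-1}+C_\lambda C^k\ell_k^{-1}.
\]

The vectors $\dot{\mathsf c}$ and $\mu_{\mathsf c}n$ are fixed linear functions of the two traces of $\na\psi^{k-1}$ at $\mathsf c$. Hence $|\ddot{\mathsf c}|+|\dot\mu_{\mathsf c}|\le C\Lambda_{k-1}+C_\lambda C^k\ell_k^{-1}$. After composition with $\Xi^k$, the quantities $\ff$, $\mathsf G/\ell_k$ and $\mathsf H\circ(\Xi^k)^{-1}/\ell_k$ are linear in $\na\psi^{k-1}$, $\dot{\mathsf c}$ and $\mu_{\mathsf c}$. The coefficients are functions of $(\sigma,z)$, of size $O(Me^{-d})$ by \eqref{M1}, and only $\ff$ contains $\na\psi^{k-1}$. Differentiating a coefficient costs a tame factor times $\ell_k^{-1}$. Consequently
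\begin{equation}\label{Df}
\|D_k\ff\|_{1,z}+\ell_k^{-1}\big\|D_k\big(\mathsf G+\mathsf H\circ(\Xi^k)^{-1}\big)\big\|_{2,z}\le\Lambda_k'e^{-d(z)}.
\end{equation}

Let $v$ be $v^k$ times a cutoff equal to $1$ for $d\le3$ and to $0$ for $d\ge4$, and let $D=\p_t+v\cdot\na$. The bound \eqref{Df} also holds for $D\ff$. Indeed, $D\ne D_k$ only for $d\ge3$, where interior estimates for the harmonic function $\psi^{k-1}$ supply the extra derivative.

Write \eqref{hall} as $\dv\mathbf g=0$, where $\mathbf g=A\na\phi^k+\ff$. The matrix $A$ satisfies $DA=0$, and $D\mathbf g-(\mathbf g\cdot\na)v+\mathbf g\dv v$ is again divergence-free. So $D\phi^k$ solves \eqref{hall} with the source
\[
D\ff-A\sum_i\p_i\phi^k\,\na v_i-(\mathbf g\cdot\na)v+\mathbf g\dv v,
\]
whose $\|\cdot\|_{1,z}$-norm is at most $\Lambda_k'e^{-d(z)}$, after enlarging the constants in $\Lambda_k'$. We apply Lemma~\ref{elliptic} with the \emph{constant} weight $\varpi=C\Lambda_k'$. Together with \eqref{tilde} and \eqref{Df}, this gives
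\[
\Lambda_k\le CK\Lambda_k',\qquad \sup|D\phi^k|\le CK\Lambda_k'\ell_k^{9/10}.
\]
As $CKM\le N$, induction shows that $\ell_k\Lambda_k$ and $\ell_k\Lambda_k'$ are tame. Hence $\ell_k^{1/10}\p_t\phi^k$ is tame. Finally, $D_k\tilde\psi^k-D_{k-1}\psi^{k-1}=O(\ell_k\Lambda_k')$ by \eqref{tilde} and \eqref{Df}, so $\p_t(\tilde\psi^k-\psi^{k-1})$ is tame.
\end{proof}

To make the time derivatives summable, we cut off the far field of each $g_k$. Let $\delta_k=\ell_k^{1/2}$ and
\[
\chi_k(t,x)=\vartheta_0\Big(\frac{4^k}{\delta_k}\int_{\mathbb S^1}\vartheta\Big(\frac{x-\Phi^k_t(\alpha)}{4\delta_k}\Big)\dd\alpha\Big),
\]
where $\vartheta_0$ is smooth and increases from $\vartheta_0(0)=0$ to the value $1$ on $[1,\infty[$. Then $\chi_k=1$ within distance $\delta_k$ of $\G^k_t$, and $\chi_k=0$ beyond distance $4\delta_k$. Its support has area at most $C^k\delta_k$. Also $|\na^l\chi_k|\le C^k\delta_k^{-l}$ for $l\le2$, and $\delta_k\p_t\chi_k$ is tame. Define
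\[
\Psi^n=\psi^0+\sum_{k=1}^n\chi_kg_k,\qquad b^n=\na^\perp\Psi^n .
\]
The function $\Psi^n$ equals $\psi^n$ near $\G^n$, and it is smooth off $\G^n$. By Lemma~\ref{time},
\begin{equation}\label{sum1}
\|\na(\chi_kg_k)\|_{L^2}+\|\p_t(\chi_kg_k)\|_{L^2}\le C_\lambda C^k\ell_k^{\frac14-\frac1{10}} .
\end{equation}
Since $g_k$ is harmonic within distance $\delta_k/2$ of $\supp\na\chi_k$, we also have
\begin{equation}\label{sum2}
\Delta\Psi^n=K\nu^n+\sum_{k=1}^nf_k,\qquad f_k=2\na\chi_k\cdot\na g_k+g_k\Delta\chi_k,\qquad \|f_k\|_{L^1}\le C_\lambda C^k\ell_k^{\frac9{10}-\frac12}.
\end{equation}
Finally, let $x\in U^k_t$, let $x'$ be a nearest point of $\G^k_t$, and let $l=1,2$. Then
\begin{equation}\label{tail}
|\na^l(\chi_k\phi^k)(x)|\le C\lambda^{-1}\mu^k(x')\,\ell_k^{1-l}\big(1+|x-x'|/\ell_k\big)^{\frac13-l}.
\end{equation}
Where $\chi_k$ is locally constant, this follows from \eqref{ell}. Elsewhere, the left side is at most $C^k\lambda^{-1}\ell_k^{9/10}\delta_k^{-l}$, and the right side is at least $2^{-k}\lambda^{-1}\ell_k^{5/6}\delta_k^{-l}$.

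\subsection{Separation of particles}\label{sep}
For this subsection only, put $\chi_k=1$ for $t>1$, so that \eqref{tail} holds at all times.

Fix $n$. The field $b^n$ is smooth up to the boundary of $U^n$, and $\mu^n>0$. Hence each point of $\G^n_t$ emits a unique trajectory into $U^n$, which never leaves $U^n$. Fix a time $t_*\le\frac12$ and a mass coordinate $\alpha_*$. Let $X$ and $Y$ be the trajectories emitted at time $t_*$ from the points with mass coordinates $\alpha_*$ and $\alpha_*+\ell_n^{1/2}$. Then
\begin{equation}\label{start}
\ell_n\le C^{-n}\ell_n^{1/2}\le|X(t_*)-Y(t_*)|\le C^n\ell_n^{1/2}.
\end{equation}

\begin{lemma}\label{separation}
$\E|X(1)-Y(1)|\ge c_\lambda>0$, uniformly in $n$, $t_*$ and $\alpha_*$.
\end{lemma}

\begin{proof}
{\bf Step 1: Zones.} The particle $X$ passes successively through zones $k=n,\dots,1$. In zone $k$ we use
\[
\bar X=(\Xi^k)^{-1}X,\qquad \bar Y=(\Xi^k)^{-1}Y,\qquad y=\frac{\dist(\bar X,\G^{k-1})}{\ell_k},\qquad Z=\log^+\frac{\ell_k}{N|\bar X-\bar Y|}.
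\]
Zone $k$ ends when $y$ reaches $N^{2/3}$. It begins with $y=0$ if $k=n$, and with $\frac12\le yN^{1/3}\le2$ otherwise. Let $\bar X'$ be the nearest point of $\G^{k-1}$ to $\bar X$, and $\mu=\mu^{k-1}(\bar X')$. The particle's clock $s$ starts at zero on entry to the zone, and $\dot s=\mu/\ell_k$.

As long as $y\ge\frac12N^{-1/3}$, or if $k=n$, the particle $X$ is away from all patches of levels $k+1,\dots,n$, and $\chi_j=1$ near $X$ for $j<k$. So near $X$ we have $\Psi^n=\tilde\psi^k+\mathcal E$, where $\mathcal E=\sum_{j=k}^n\chi_j\phi^j$. Therefore
\[
\dot{\bar X}=\mathbf u(\bar X)+\na^\perp\mathsf H(\bar X),\qquad \mathbf u=\na^\perp(\psi^{k-1}+\mathcal E\circ\Xi^k),
\]
and the same equation holds for $\bar Y$ whenever $Z>0$. We claim that
\begin{equation}\label{drift}
|\mathbf u(\bar X)-\na^\perp\psi^{k-1}(\bar X')|\le\frac{C\mu}\lambda,\qquad |\na\mathbf u|\le\frac{C\mu}{\lambda\ell_k}(1+y)^{-9/8}\quad\text{on }U^{k-1}\cap\B_{2\ell_k/N}(\bar X).
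\end{equation}
Measure gradients in the unit $\mu/\ell_k$. The contribution of $\psi^{k-1}$ to $\na\mathbf u$ is $O(K^2/N)$, and $K^2/N\le\lambda^{-1}N^{-3/4}$. By \eqref{tail} and \eqref{M1}, the term $j=k$ contributes $O(\lambda^{-1}(1+y)^{-5/3})$. By \eqref{tail} and \eqref{ratio}, the terms $j>k$ contribute at most
\[
C\lambda^{-1}\sum_{i\ge1}2^iN^i(yN^i)^{-5/3}\le C\lambda^{-1}N^{-2/3}y^{-5/3}\le C\lambda^{-1}(1+y)^{-5/3}.
\]
This proves the second bound. The first follows in the same way from \eqref{tail} with $l=1$.

Recalling the normal speed of $\G^{k-1}$, we obtain
\begin{equation}\label{depth}
\frac{\mathrm dy}{\mathrm ds}=1+O(1/\lambda)\qquad\text{wherever }\na\mathsf H(\bar X)=0 .
\end{equation}
This applies for $y\le\frac12$, so $y$ never falls below its entry value. In all cases, $\bar X$ moves at speed at most $C\lambda^{1/2}\mu$ relative to any carrier within distance $10M\ell_k$.

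\smallskip\noindent{\bf Step 2: One stirring step.}
Call a step of a carrier of level $k$ \emph{relevant} if, at its start, the particle is in zone $k$ with $\frac12\le y\le12$, and the local coordinate $z$ of $\bar X$ satisfies $|z|\le M+1$. During one step $z$ moves by $O(1/\lambda)$. So relevant steps do not overlap, and outside them $\mathsf H$ vanishes on $\B_{2\ell_k/N}(\bar X)$. Let $T$ be the number of relevant steps.

In the $i$-th relevant step use the time $\tau\in[0,1]$, with $\mathrm d\tau=m\dd\sigma$. Let $\alpha=\lambda e\cdot z+\varphi$, and let $a_0,\alpha_0$ be the initial values of $a(z),\alpha$. By causality, $(e,\alpha_0)$ is uniformly distributed conditionally on the past. From \eqref{H} and \eqref{drift},
\[
\frac{\mathrm dz}{\mathrm d\tau}=-\frac{\mathbf e_2}m-\frac{a_0}\lambda\beta(\tau)^2\sin\alpha\;e^\perp+O(\lambda^{-2}),\qquad\text{so}\qquad \alpha=\alpha_0-\frac{\tau\lambda}m\,e\cdot\mathbf e_2+O(1/\lambda).
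\]
Since $y=-z_2+O(1/M)$, the increment of $y$ is $1/m+\zeta_i+O(\lambda^{-2})$, where $|\zeta_i|\le1/\lambda$ and $\zeta_i$ has conditional mean zero. The step lasts $(1+O(1/\lambda))/m$ in the clock $s$. Hence, if $l$ relevant steps have been completed, then $l\le2ms$ and
\begin{equation}\label{y}
y=s\big(1+O(\lambda^{-1/2})\big)+\sum_{i\le l}\zeta_i+O(1/\lambda).
\end{equation}

Let $\mathbf v=Q^\top(\bar X-\bar Y)$. While $Z>0$,
\[
\frac{\mathrm d\mathbf v}{\mathrm d\tau}=-\beta(\tau)^2a_0\cos\alpha_0\,(e\cdot\mathbf v)\,e^\perp+O(\lambda^{-1/2})|\mathbf v| .
\]
In particular, $Z$ changes by $O(1)$ in the step. Let $\mathbf v_0$ be the initial direction of $\mathbf v$, and put
\[
\varkappa=a_0\cos\alpha_0,\qquad \gamma_i=\log|\mathbf v_0-\varkappa(e\cdot\mathbf v_0)e^\perp| .
\]
Either $Z$ vanishes at some moment of the step, or the equation holds throughout. Hence
\begin{equation}\label{onestep}
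Z_{\rm end}\le\max\{Z_{\rm start}-\gamma_i+C\lambda^{-1/2},\,C\}.
\end{equation}
In complex notation, $\gamma_i=\log|1-\frac{i\varkappa}2-\frac{i\varkappa}2e^2\bar{\mathbf v}_0^2|$. By the mean value property, its average over $e$ is $\frac12\log(1+\varkappa^2/4)$. So the conditional mean of $\gamma_i$ is always nonnegative, and it is at least $c$ if $a_0=1$.

\smallskip\noindent{\bf Step 3: The number of steps.}
Here and in Step 4, probabilities are conditional on the past at the entry to zone $k$. Put $\zeta_i=0$ for $i>T$. If $T>l\ge100m$, then $y\le12$ at the start of step $l+1$, and \eqref{y} forces $\sum_{i\le l}\zeta_i\le-l/(8m)$. By Azuma's inequality this has probability at most $\exp(-c\lambda^{1/2}l/m)$. Thus
\begin{equation}\label{T}
\E\,e^{T/m}\le C .
\end{equation}
By \eqref{y}, the zone ends at a clock time at most $2N^{2/3}+2T/\lambda$.

We claim that, with probability at least $c$, there are at least $m$ relevant steps with $a_0=1$. Let $\mathcal A$ be the event that $|\sum_{i\le l}\zeta_i|\le\frac1{10}$ for all $l\le20m$. By Doob's inequality it has probability $1-O(\lambda^{-1/2})$. On $\mathcal A$ we have $|y-s|\le\frac15$ for $s\le10$.

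Let $\mathcal B$ be the event that, after the entry to the zone, the first candidate of level $k$ within $6M\ell_k$ of $\bar X$ appears at a time $s\in[3,4]$, and lies within $M\ell_k/4$ of $\bar X$. For $s\le4$ we have $y\le C\lambda^{1/2}\ll M$. In the clock $s$, candidates therefore appear in the larger ball at rate at most $13$, and in the smaller ball at rate at least $1/3$. So $\mathcal B$ has probability at least $e^{-52}/3$.

On $\mathcal B$ this candidate is accepted. Indeed, a living carrier within $4M\ell_k$ of it would have been born less than two clock units earlier, within $5M\ell_k$ of $\bar X$. On $\mathcal A\cap\mathcal B$, we have $|z|\le M/2$ and $2\le-z_2\le10$ during the whole life of the new carrier. This proves the claim. By Step 2 and optional stopping,
\begin{equation}\label{gain}
\E\sum_{i\le T}\gamma_i\ge cm .
\end{equation}

\smallskip\noindent{\bf Step 4: From zone to zone.}
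Outside relevant steps, \eqref{drift} gives $|\mathrm dZ/\mathrm ds|\le C\lambda^{-1}(1+y)^{-9/8}$, while $\mathrm dy/\mathrm ds\ge\frac12$. Each relevant step lowers $y$ by at most $C/\lambda$. So the total change of $Z$ outside relevant steps is at most $1+T/\lambda$.

Let $Z_k$ be the value of $Z$ on entry to zone $k$, and let $Z_0=\log^+(N|X-Y|)^{-1}$ on exit from zone $1$. A change of zone increases $Z$ by at most $\log N+1$. Iterating \eqref{onestep}, we obtain
\[
Z_{k-1}\le\max\{Z_k+\Upsilon,\;C(T+m)\},\qquad \Upsilon=-\sum_{i\le T}\gamma_i+C\lambda^{-1/2}T+2\log N .
\]
By \eqref{param}, \eqref{T} and \eqref{gain}, $\E\Upsilon\le-cm$. Also $|\Upsilon|\le C(T+m)$. By \eqref{T}, for a small absolute constant $c_1$ we then have
\[
\E\,e^{c_1\Upsilon/m}\le1-cc_1+Cc_1^2\le1-c_2
\]
with $c_2>0$. Taking full expectations,
\[
\E\,e^{c_1Z_{k-1}/m}\le(1-c_2)\,\E\,e^{c_1Z_k/m}+C .
\]
Since $Z_n=0$ by \eqref{start}, it follows that $\E Z_0\le Cm$, uniformly in $n$.

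\smallskip\noindent{\bf Step 5: Conclusion.}
For $t\le1$ we have $\mu^{k-1}\ge2^{-k}$. The expected time spent in the zones during $[0,1]$ is thus at most $C\sum_k2^k\ell_kN^{2/3}\le CN^{-1/3}$. So, with probability at least $\frac12$, the particle leaves zone $1$ before $t=1$ and $Z_0\le Cm$. It is then at distance $N^{-1/3}$ inside the expanding circle $\G^0$. From this moment until $t=1$, the field $b^n$ vanishes on $\B_{1/N}(X)$, because $\psi^0$ is constant there and all the $\chi_k$ vanish. Hence $|X(1)-Y(1)|\ge e^{-Cm}/N$.
\end{proof}

\subsection{Conclusion}
\begin{proof}[Proof of Proposition~\ref{front}]
The random variables
\[
\mathcal I_n=\int_0^{1/2}\!\!\int_0^{2\pi}|X(1)-Y(1)|\dd\alpha_*\dd t_*
\]
are uniformly bounded, and $\E\mathcal I_n\ge c_\lambda$ by Lemma~\ref{separation}. By Fatou's lemma there is a realisation with $\limsup\mathcal I_n>0$. We fix it.

The maps $\Phi^k_t$ converge uniformly to a map $\Phi_t$, with $|\Phi_t-\Phi^k_t|\le\ell_{k+1}$. This map is injective, because $\Phi^k_t$ has bi-Lipschitz constant $2^{k+1}$ and $2^k\ell_{k+1}\to0$. Put $U_t=\Phi_t(\B_1)$. Its boundary is within $\ell_{k+1}$ of a curve of length $C2^k$ for every $k$, so it is null.

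By \eqref{sum1}, $\Psi^n$ converges to some $\Psi$, and the first derivatives converge in $C_tL^2_{\rm loc}$. Off $\Sigma$ the sequence is locally eventually constant, so $\Psi$ is smooth there. Property (b) follows from \eqref{sum2}, since $\nu^n_t\ge0$ has mass $2\pi$.

For (c), take $k$ large. In $U^{k-1}_t$, let $\theta$ be a nondecreasing function of $y=\dist(\cdot,\G^{k-1}_t)/\ell_k$ which passes from $0$ to $1$ on $[N^{1/2},2N^{1/2}]$, and let $\theta=0$ elsewhere. In this range $\Xi^k={\rm id}$ and $\mathsf H=0$. The pointwise estimate \eqref{depth} then gives $\p_t\theta+b\cdot\na\theta\ge0$.

For (d), choose $i\in\{1,2\}$ and a subsequence along which $\iint|X_i(1)-Y_i(1)|$ stays bounded below. Define
\[
\rho^n(t)=\frac12\int_0^{\min\{t,1/2\}}\!\!\int_0^{2\pi}{\rm sign}\big(X_i(1)-Y_i(1)\big)\big(\delta_{X(t)}-\delta_{Y(t)}\big)\dd\alpha_*\dd t_* .
\]
The measure $\mathrm d\alpha_*\dd t_*$ is the flux of the incompressible flow into $U^n$. Its images under $X(t)$ and $Y(t)$ are therefore Lebesgue measure on a subset of $U^n_t$, and $|\rho^n|\le\1_{U^n}$. By \eqref{start}, $\rho^n$ solves the continuity equation for $b^n$, with zero initial datum, up to a source that tends to zero against Lipschitz functions. So any weak-star limit $\rho$ solves the equation for $b$, and $|\rho|\le\1_{\mathcal U}$. Testing with $x_i$, we get
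\[
\iint b_i\,\rho\dd x\dd t=\lim\int x_i\,\rho^n(1)\dd x=\lim\frac12\iint|X_i(1)-Y_i(1)|\dd\alpha_*\dd t_*>0 .
\]
Thus $\rho\ne0$.

It remains to localise. Multiply $\Psi$ by a cutoff in $C_c^\infty(\B_3)$ equal to one on $\B_2$. Subtract a time-dependent multiple of a bump supported in $\B_3\setminus\overline\B_2$, so that $\int\Psi\dd x=0$. Then take a smooth nondecreasing function $h$ with $h=0$ near $0$ and $h=1$ near $1$. Replace $\Psi(t)$, $U_t$, $\theta(t)$, $\rho(t)$ by $\dot h(t)\Psi(h(t))$, $U_{h(t)}$, $\theta(h(t))$, $\rho(h(t))$. Now (a)--(d) all hold.
\end{proof}

\section{Proof of the main theorems; convex integration}\label{proof}

\subsection{Initialisation}
Choose compact intervals $J=[t_0,t_1]\Subset\mathring I$ and a point $x_0$ with $I\times\{x_0\}\subset\mathcal O$. Let $r$ be small, and let $B=\B_{4r}(x_0)$. We rescale the objects of Proposition~\ref{front}, keeping their names; the new stream function is
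\[
\frac{r^2}{|J|}\,\Psi\Big(\frac{t-t_0}{|J|},\frac{x-x_0}r\Big).
\]

Take cutoffs $\chi'\in C_c^\infty(\mathring I)$ and $\chi''\in C_c^\infty(\B_6)$, with values in $[0,1]$, equal to one on $J$ and on $\B_5$ respectively. Let $g=\chi'(t)\chi''(\frac{x-x_0}r)\bar\psi$, where $\bar\psi$ is the local stream function of $\bar u$, normalised by $\int\chi''(\frac{x-x_0}r)\bar\psi\dd x=0$. Set
\[
v=b-\na^\perp g,\qquad u_0=\bar u+v,\qquad R_0=\RR\p_tv+\bar u\otimes v+v\otimes\bar u+v\otimes v .
\]
Then $(u_0,R_0)$ is an Euler--Reynolds pair, and $u_0=b$ on $J\times\B_{5r}(x_0)$. By Proposition~\ref{front}(a) and \eqref{antidiv}, $R_0\in C_tL^1$, and $R_0$ vanishes for $t\notin I$.

On $\supp g$ we have $|\bar\psi|+|\p_t\bar\psi|=O(r)$. Hence $\|v\|_{C_tL^2}$, the total variations of both parts of $\curl v$, and $\|R_0\|_{C_tL^1}$ tend to zero with $r$. Fix $r$ so small that the first three add up to at most $\e/2$, and $\|R_0\|_{C_tL^1}\le\e_0:=(\e/4C_0)^2$. Put
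\[
\e_q=4^{-q}\e_0,\qquad \Sigma'=\Sigma\cup(J\times\p B).
\]
Let $\rho_0$ be the solution given by Proposition~\ref{front}(d).

\subsection{Iteration scheme}
We construct Euler--Reynolds pairs $(u_q,R_q)$ and functions $\rho_q$ on $J\times\R^2$ such that:
\begin{itemize}
\item $R_q\in C_tL^1$ vanishes for $t\notin I$, and $\|R_q\|_{C_tL^1}\le\e_q$;
\item $u_q-u_0\in C_tL^2\cap L^\infty_tW^{1,\infty}$, and this difference vanishes near $\Sigma'$;
\item $\rho_q$ solves \eqref{CE} for the field $u_q$ with zero datum at $t_0$, and $|\rho_q|\le\1_{\mathcal U}$.
\end{itemize}

\noindent{\bf Step 1: The velocity.}
Apply Lemma~\ref{key} to $R_q$ and $\Sigma'$, with $\delta=\e_q$ and error $\e_{q+1}/2$. The field $u_q+w_j$ has the stress $R'_j+u_q\otimes w_j+w_j\otimes u_q$. On $I$, the field $u_q$ is the sum of an element of $C_tL^3$ and an arbitrarily small element of $C_tL^2$. The $w_j$ are bounded in $C_tL^2$ and tend to zero in $C_tL^{3/2}$. Hence
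\begin{equation}\label{cross}
\|u_q\otimes w_j\|_{C_tL^1}\longrightarrow0,
\end{equation}
and the new stress has norm at most $\e_{q+1}$ for large $j$.

\smallskip\noindent{\bf Step 2: The scalar.}
There is a neighbourhood $\NN$ of $\Sigma$ in $J\times\R^2$, independent of $j$, on which $u_q+w_j=u_q=b$. Take $\theta$ from Proposition~\ref{front}(c), and let $S=\p_t\theta+b\cdot\na\theta\ge0$. Then $\theta$ solves the continuity equation with source $S$, for $u_q$ and for every $u_q+w_j$. Likewise $\theta\rho_q$ solves it for $u_q$ with source $S\rho_q$.

These fields are Lipschitz in $x$ near $\supp\theta$. By cutting off their stream functions, we may regard them as globally Lipschitz and divergence-free for the next argument. Let $\tilde\rho_j$ solve the equation for $u_q+w_j$, with source $S\rho_q$ and zero initial datum. As $|S\rho_q|\le S$, integration along characteristics gives $|\tilde\rho_j|\le\theta$. In particular, the cutoff of the fields plays no role.

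Any weak-star limit of $\tilde\rho_j$ solves the same problem for $u_q$, and is supported in $\supp\theta$. By uniqueness for Lipschitz fields it equals $\theta\rho_q$. Since $w_j(1-\theta)\rho_q=0$, the function
\[
\rho_{q,j}=(1-\theta)\rho_q+\tilde\rho_j
\]
solves \eqref{CE} for $u_q+w_j$. It satisfies $|\rho_{q,j}|\le\1_{\mathcal U}$ and converges weakly-star to $\rho_q$.

We set $u_{q+1}=u_q+w_j$ and $\rho_{q+1}=\rho_{q,j}$, with $j$ so large that Step 1 applies and
\begin{equation}\label{keep}
\Big|\iint(\rho_{q+1}-\rho_q)\rho_0\Big|\le2^{-q-2}\iint\rho_0^2 .
\end{equation}

\subsection{Passage to the limit}
\begin{proof}[Proof of Theorem~\ref{main}]
We have $\sum_qC_0\sqrt{\e_q}=\e/2$. So $u_q-u_0$ converges in $C_tL^2$, and its curl converges in $C_tL^1$. As $R_q\to0$, the limit $u$ is a weak solution, and it satisfies (1).

Let $\rho$ be a weak-star limit point of the $\rho_q$, extended by zero to $t\le t_0$. It solves \eqref{CE} for $u$ and satisfies $|\rho|\le\1_B$. By \eqref{keep}, $\iint\rho\rho_0\ge\frac12\iint\rho_0^2$, so $\rho\ne0$. If $\rho^2$ solved \eqref{CE}, then $\int\rho^2\dd x$ would be constant, hence zero. This proves (2).

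Each $u_q$ vanishes near $\p B$ for $t\in J$. So $\1_B$ solves \eqref{CE} on $J$ for each $u_q$, and therefore for $u$. Thus $\1_B$ and $\1_B+\rho$ are distinct nonnegative solutions with the same datum at $t_0$. Now (3) follows from (F4).
\end{proof}

\subsection{Constant energy}
\begin{proof}[Proof of Theorem~\ref{energy}]
We run the scheme on $\R\times\R^2$ with $\bar u=0$ and $\e=1/2$, and insert one more operation before each stage.

Fix a radial $\zeta\in C_c^\infty(\B_1)$ with $\int\zeta=0$ and $\|\na\zeta\|_{L^2}=1$. Fix pairwise disjoint discs with centres $x_q$, lying in a bounded set away from $\overline B$. Before stage $q$ we add to $u_q$ the field
\[
z_q=a_q(t)\,\na^\perp\big[\zeta\big((x-x_q)/r_q\big)\big],
\]
supported in the $q$-th disc. Here $a_q$ is smooth, and constant on each component of $\R\setminus I$.

Since $\dv(z_q\otimes z_q)\equiv0$, this adds $\RR\p_tz_q+u_q\otimes z_q+z_q\otimes u_q$ to the stress. For $t\notin I$ the added stress vanishes, because $u_q$ is then the sum of the earlier, disjointly supported fields $z_i$. It tends to zero in $C_tL^1$ as $r_q\to0$, by \eqref{antidiv} and the argument for \eqref{cross}. We may have arranged $\|R_q\|_{C_tL^1}<\e_q$, and then this bound persists. The function $\rho_q$ is not affected. The quantity $\|u_q(t)\|^2_{L^2}$ increases by $a_q(t)^2+o(1)$, and $\|\curl z_q\|_{L^1}\le C|a_q|$.

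Let $\kappa_q=C_0^2\e_q$, and call $1-\|u_q(t)\|_{L^2}^2$ the \emph{gap}. It is continuous, and constant on each component of $\R\setminus I$. If it exceeds $3\kappa_q$, as it does for $q=0$, we choose $a_q$ and $r_q$ so that the new gap lies in $[2\kappa_q,3\kappa_q]$. By \eqref{cross}, the addition of $w_j$ then lowers it by $\|w_j(t)\|^2_{L^2}+o(1)$, and $\|w_j(t)\|^2_{L^2}\le\kappa_q$. For large $j$, the gap of $u_{q+1}$ therefore lies in $]3\kappa_{q+1},16\kappa_{q+1}[$.

The induction thus continues, with $|a_q|\le4\sqrt{\kappa_q}$ for $q\ge1$. All series converge as before, and the gap tends to zero. The rest of the proof is unchanged.
\end{proof}

\section{Concluding remarks}\label{remarks}

\subsection{Classical weak solutions}
In Theorem~\ref{main}, the difference between $\p_t(u-\bar u)$ and $-\mathbf P\dv(u\otimes u-\bar u\otimes\bar u)$ is free of divergence and curl. After averaging in time it lies in $H^{-3}(\R^2)$, so it vanishes. Thus $u-\bar u$ is Lipschitz in time with values in $H^{-3}$. If $\bar u$ is a classical weak solution in the sense of \cite{DM,Li}, then so is $u$.

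\subsection{Open problems}
The singular part of our vorticity has one sign, but its integrable part has both. We do not claim that our solutions are limits of smooth Euler or Navier--Stokes flows. Two questions therefore remain.
\begin{itemize}
\item Does every weak solution of \eqref{Euler} whose whole vorticity is a nonnegative measure have the renormalisation property?
\item Is this true at least for the solutions which Delort obtains from smooth approximations?
\end{itemize}
By Theorems~\ref{main} and~\ref{energy}, a positive answer cannot rest only on the equations, the conservation of energy and the sign of the singular part.

\begin{thebibliography}{99}
\bibitem{Ah} L. Ahlfors, \emph{Quasiconformal reflections}, Acta Math. 109 (1963).
\bibitem{Ai} M. Aizenman, \emph{On vector fields as generators of flows: a counterexample to Nelson's conjecture}, Ann. of Math. 107 (1978).
\bibitem{Amb} L. Ambrosio, \emph{Transport equation and Cauchy problem for BV vector fields}, Invent. Math. 158 (2004).
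\bibitem{AC} L. Ambrosio, G. Crippa, \emph{Continuity equations and ODE flows with non-smooth velocity}, Proc. Roy. Soc. Edinburgh A 144 (2014).
\bibitem{BBC} A. Bohun, F. Bouchut, G. Crippa, \emph{Lagrangian solutions to the 2D Euler system with $L^1$ vorticity and infinite energy}, Nonlinear Anal. 132 (2016).
\bibitem{BC} F. Bouchut, G. Crippa, \emph{Lagrangian flows for vector fields with gradient given by a singular integral}, J. Hyperbolic Differ. Equ. 10 (2013).
\bibitem{BCK} E. Bru\`e, M. Colombo, A. Kumar, \emph{Flexibility of two-dimensional Euler flows with integrable vorticity}, arXiv:2408.07934.
\bibitem{Ch} E. W. Cheney, \emph{Introduction to Approximation Theory}, McGraw-Hill, 1966.
\bibitem{Choi} H. Choi, \emph{Nonuniqueness of solutions to 2D incompressible Euler equations with unbounded vorticity}, arXiv:2610.37653.
\bibitem{Coi} M. P. Coiculescu, \emph{Non-uniqueness of weak solutions to the unforced two-dimensional Euler equations with vorticity in $L^1\cap L^p$, I, II}, arXiv:2610.30655, arXiv:2611.10211.
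\bibitem{CDS} G. Crippa, C. Donadello, L. V. Spinolo, \emph{Initial-boundary value problems for continuity equations with BV coefficients}, J. Math. Pures Appl. 102 (2014).
\bibitem{CNSS} G. Crippa, C. Nobili, C. Seis, S. Spirito, \emph{Eulerian and Lagrangian solutions to the continuity and Euler equations with $L^1$ vorticity}, SIAM J. Math. Anal. 49 (2017).
\bibitem{DL} C. De Lellis, \emph{Ordinary differential equations with rough coefficients and the renormalization theorem of Ambrosio}, S\'eminaire Bourbaki, Exp. 972, Ast\'erisque 317 (2008).
\bibitem{DLS} C. De Lellis, L. Sz\'ekelyhidi, \emph{The Euler equations as a differential inclusion}, Ann. of Math. 170 (2009).
\bibitem{Delort} J.-M. Delort, \emph{Existence de nappes de tourbillon en dimension deux}, J. Amer. Math. Soc. 4 (1991).
\bibitem{Dep} N. Depauw, \emph{Non unicit\'e des solutions born\'ees pour un champ de vecteurs BV en dehors d'un hyperplan}, C. R. Math. Acad. Sci. Paris 337 (2003).
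\bibitem{DPL} R. J. DiPerna, P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
\bibitem{DM} R. J. DiPerna, A. J. Majda, \emph{Concentrations in regularizations for 2-D incompressible flow}, Comm. Pure Appl. Math. 40 (1987).
\bibitem{GM} J. B. Garnett, D. E. Marshall, \emph{Harmonic Measure}, Cambridge University Press, 2005.
\bibitem{GH} O. Glass, T. Horsin, \emph{Approximate Lagrangian controllability for the 2-D Euler equation. Application to the control of the shape of vortex patches}, J. Math. Pures Appl. 93 (2010).
\bibitem{Ha} B. Hajek, \emph{Hitting-time and occupation-time bounds implied by drift analysis with applications}, Adv. Appl. Probab. 14 (1982).
\bibitem{HQSZ} T. Y. Hou, X. Qin, P. Song, W. Zhang, \emph{Nonuniqueness of the 2D Euler evolutions with $L^1\cap L^p$ vorticity}, arXiv:2610.40553.
\bibitem{Li} S. Li, \emph{Global weak solutions to the two-dimensional Euler equations with initial vorticity of arbitrary sign}, arXiv:2611.39779.
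\bibitem{MS} O. Martio, J. Sarvas, \emph{Injectivity theorems in plane and space}, Ann. Acad. Sci. Fenn. Ser. A I Math. 4 (1979).
\bibitem{Ng} Q.-H. Nguyen, \emph{Quantitative estimates for regular Lagrangian flows with BV vector fields}, Comm. Pure Appl. Math. 74 (2021).
\bibitem{Pi} R. T. Pierrehumbert, \emph{Tracer microstructure in the large-eddy dominated regime}, Chaos Solitons Fractals 4 (1994).
\bibitem{VW} I. Vecchi, S. Wu, \emph{On $L^1$-vorticity for 2-D incompressible flow}, Manuscripta Math. 78 (1993).
\end{thebibliography}

\end{document}
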